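\documentclass[11pt, reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ps}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\'et}}

\title{Wild ramification in the division fields of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
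Let $E$ be the elliptic curve $X_0(24)$. We prove that the division field $\Q(E[p])$ is wildly ramified at $p$ for a set of primes $p$ of lower density greater than $1/19$. At these primes, $E$ is not congruent modulo $p^2$ to the canonical lift of its reduction. To our knowledge, no elliptic curve over $\Q$ was previously known to have infinitely many such primes. The proof realises one finite hypergeometric sum both on $E$ and on a threefold, and then applies an argument in the style of Ap\'ery to a recurrence attached to the threefold.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
In what follows, $p$ always stands for a prime greater than $3$. The \emph{lower density} of a set of primes $\mathcal{P}$ is $\liminf_{x\to\infty}\#\{p\in\mathcal{P}\mid p\le x\}/\pi(x)$. We write $d_n$ for the least common multiple of $1,\dots,n$.

Let $E$ be an elliptic curve over $\Q$ with good ordinary reduction at $p$. As a module over an inertia group at $p$, its $p$-torsion is an extension
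\begin{equation}\label{eq:extension}
0\longrightarrow\mu_p\longrightarrow E[p]\longrightarrow\Z/p\Z\longrightarrow0.
\end{equation}
We call $p$ a \emph{split prime} of $E$ if this extension splits, and a \emph{wild prime} otherwise. The ramification index of $p$ in $\Q(E[p])$ is $p-1$ in the first case and $p(p-1)$ in the second. At a supersingular prime the ramification is tame (see \cite[\S1.11]{Serre72}). Thus, the wild primes are exactly the primes of good reduction at which $\Q(E[p])$ is wildly ramified.

\subsection{Motivation}
The class of \eqref{eq:extension} is the Kummer class of the Serre--Tate parameter $q_E\in1+pW(\overline{\F}_p)$. Hence, $p$ is split if and only if $q_E\equiv1\pmod{p^2}$, that is, if and only if $E$ agrees modulo $p^2$ with the canonical lift of its reduction. By the work of Gross \cite{Gross} and of Coleman and Voloch \cite{CV}, this is also the condition for the newform of $E$ to have a companion form modulo $p$.

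If $E$ has complex multiplication, then every large ordinary prime is split. If it does not, then $q_E\neq1$ (see \cite[Chapter IV, Appendix]{Serre68}), and one expects $p$ to be split with probability about $1/p$. David and Weston \cite{DW} studied the closely related condition $E(\Q_p)[p]\neq0$, and showed that it is rare on average over $E$. For a fixed curve, however, the following question has been open, as far as we know in every single case:
\begin{center}
\emph{Does $E$ have infinitely many wild primes?}
\end{center}
This is the analogue, for the Serre--Tate parameter, of asking for infinitely many non-Wieferich primes. The latter problem was solved very recently by Bachmann, who adapted a determinant method of Matsusaka \cite{Matsusaka}.

\begin{theo}[\cite{Bachmann}]\label{theo:Bachmann}
There are infinitely many primes $p$ such that $2^{p-1}\not\equiv1\pmod{p^2}$.
\end{theo}

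These primes have since been shown to have lower density greater than $1/3$ \cite{third}. Such results concern mixed Tate motives, for which the quantity to be controlled is a truncated harmonic sum. They give no information on $q_E$.

\subsection{Our results}
From now on, $E$ is the modular curve $X_0(24)$, with equation
\[
E:\ y^2=x(x+1)(x+4).
\]
Its $j$-invariant $35152/9$ is not an integer, so $E$ has no complex multiplication. We answer the question for this curve. Put
\[
\eta\coloneqq\frac1{12}\Bigl(\frac{16}{3}-\log108\Bigr)=0.0542\ldots>\frac1{19}.
\]

\begin{theo}\label{theo:main}
The wild primes of $E$ have lower density at least $\eta$.
\end{theo}

\begin{corol}\label{cor:main}
Let $E'$ be an elliptic curve over $\Q$ which is isogenous to $E$ over $\overline{\Q}$. For a set of ordinary primes $p$ of lower density at least $\eta$, the ramification index of $p$ in $\Q(E'[p])$ is $p(p-1)$, and $E'$ is not congruent modulo $p^2$ to the canonical lift of its reduction.
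\end{corol}

The expected density is $1$, for every curve without complex multiplication. We do not prove this for $E$, and we do not treat other geometric isogeny classes.

Theorem \ref{theo:main} is a consequence of two statements about one recurrence. Let $\K\coloneqq\{\frac12,\frac32,\frac52,\dots\}$. By a \emph{solution}, we mean a sequence of rational numbers $(A_k)_{k\in\K}$ such that
\begin{equation}\label{eq:rec}
k(k+1)^3A_{k+1}-k(2k+1)\Bigl(k^2+k+\frac{47}{144}\Bigr)A_k+\Bigl(k^2-\frac1{144}\Bigr)\Bigl(k^2-\frac{49}{144}\Bigr)A_{k-1}=0
\end{equation}
for all $k\ge\frac32$. We say that a solution \emph{vanishes at $p$} if $A_k\in p\Z_{(p)}$ for every $k\in\K$ with $p/12\le k<p/2$.

\begin{theo}\label{theo:congruence}
There is a non-zero solution which vanishes at all but finitely many split primes of $E$.
\end{theo}

\begin{theo}\label{theo:count}
For any non-zero solution, the primes at which it does not vanish have lower density at least $\eta$.
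\end{theo}

We prove Theorem \ref{theo:count} by comparing the size of an integer with the product of the primes which must divide it. The same principle underlies \cite{Matsusaka} and \cite{Bachmann}. Here, the integer is a single term of a recurrent sequence with its denominator cleared, as in the work of Ap\'ery \cite{Apery}.

The recurrence \eqref{eq:rec} comes from a fibre product of two elliptic surfaces, a threefold of the kind studied by Schoen \cite{Schoen}. We find $H^1(E)(-1)$ in its cohomology by writing one finite hypergeometric sum in two ways. The technique of changing the presentation of such a sum through the Hasse--Davenport relation, and of reading each presentation as a point count, is that of Beukers, Cohen, and Mellit \cite{BCM}, and of Abdelraouf \cite{Abdelraouf} for sums twisted by characters. The threefold has an action of $\mu_{12}$, which is the source of the number $12$ in the definition of vanishing. The congruences of Theorem \ref{theo:congruence} are read off from a local expansion of cohomology classes, an idea familiar from the Atkin--Swinnerton-Dyer congruences (see \cite{Scholl}).

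\subsection*{Structure of the paper}
Section \ref{sec:legendre} relates \eqref{eq:rec} to the product of two Gauss hypergeometric equations. In Section \ref{sec:arithmetic}, we bound the solutions and their denominators, and deduce Theorem \ref{theo:count}. Section \ref{sec:sums} contains the identity of character sums. In Section \ref{sec:threefold}, we construct the threefold and identify the relevant part of its cohomology. In Section \ref{sec:frobenius}, we study the divided Frobenius on this part, and prove Theorems \ref{theo:congruence} and \ref{theo:main}.

\section{A product of two hypergeometric equations}\label{sec:legendre}
Let $T\coloneqq t(1-t)$ and $D\coloneqq T\frac{d}{dt}$. Let $\theta_1=1/6$ and $\theta_2=1/4$, and put $c_i=\theta_i(1-\theta_i)$. The hypergeometric equation with parameters $(\theta_i,1-\theta_i;1)$ can be written as
\begin{equation}\label{eq:legendre}
D^2f=c_iTf.
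\end{equation}
Its solutions that are holomorphic at $t=0$ are the multiples of
\begin{equation}\label{eq:F}
F_1=\sum_{n\ge0}\frac{(6n)!}{(3n)!\,(2n)!\,n!}\Bigl(\frac{t}{432}\Bigr)^n,\qquad\text{respectively}\qquad F_2=\sum_{n\ge0}\frac{(4n)!}{(2n)!\,n!^2}\Bigl(\frac{t}{64}\Bigr)^n.
\end{equation}
At $t=\infty$, it has the two solutions
\begin{equation}\label{eq:u}
t^{-b}\sum_{m\ge0}\frac{(b)_m^2}{(2b)_m\,m!}\,t^{-m},\qquad b\in\{\theta_i,1-\theta_i\}.
\end{equation}
We set $\sigma\coloneqq c_1+c_2=47/144$ and $\delta\coloneqq c_2-c_1=7/144$, and note that
\[
P(k)\coloneqq k^2(k^2-1)+2\sigma k^2+\delta^2=\Bigl(k^2-\frac1{144}\Bigr)\Bigl(k^2-\frac{49}{144}\Bigr).
\]

\begin{defi}
Let $Y=\sum_kA_kt^k$ be a formal series whose exponents lie in one coset of $\Z$ in $\Q$, other than $\Z$ itself. Let $\int Y\coloneqq\sum_kA_kt^{k+1}/(k+1)$. We attach to $Y$ the vector $v(Y)$ with components
\[
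v_{00}=Y,\quad v_{10}=\tfrac12\bigl(DY-\delta\textstyle\int Y\bigr),\quad v_{01}=\tfrac12\bigl(DY+\delta\int Y\bigr),\quad v_{11}=\tfrac12\bigl(D^2Y-\sigma TY\bigr).
\]
We write $R_k(Y)$ for the left-hand side of Equation \eqref{eq:rec}.
\end{defi}

\begin{lem}\label{lem:system}
Let $\Theta\coloneqq\frac{T}{2}\sum_kR_k(Y)\,t^k/k$. Then,
\begin{equation}\label{eq:system}
\begin{aligned}
Dv_{00}&=v_{10}+v_{01}, &\qquad Dv_{10}&=c_1Tv_{00}+v_{11},\\
Dv_{01}&=c_2Tv_{00}+v_{11}, & Dv_{11}&=T(c_2v_{10}+c_1v_{01})+\Theta.
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
The first three equations follow from the definitions, since $D\int Y=TY$. For the last one, we have $Dv_{11}-T(c_2v_{10}+c_1v_{01})=\frac T2\mathcal{L}Y$, where
\[
\mathcal{L}Y\coloneqq\frac{d}{dt}\bigl(D^2Y-\sigma TY\bigr)-\sigma DY+\delta^2\textstyle\int Y.
\]
From $Dt^k=k(t^k-t^{k+1})$, we get
\[
\mathcal{L}t^k=k^3t^{k-1}-(2k+1)(k^2+k+\sigma)t^k+\frac{P(k+1)}{k+1}t^{k+1}.
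\]
Thus, the coefficient of $t^k$ in $\mathcal{L}Y$ is $R_k(Y)/k$.
\end{proof}

\begin{corol}\label{cor:product}
For $i=1,2$, let $u_i$ be one of the solutions \eqref{eq:u} of the $i$-th equation. Then, $R_k(u_1u_2)=0$ for all $k$.
\end{corol}
\begin{proof}
The leading exponent of $u=u_1u_2$ is $-\nu/12$ with $\nu\in\{5,11,13,19\}$, so $v(u)$ is defined. The series $u_1Du_2-u_2Du_1$ has derivative $\delta u$ and no constant term, so it equals $\delta\int u$. It follows that
\[
v(u)=(u_1u_2,\ u_2Du_1,\ u_1Du_2,\ Du_1Du_2).
\]
By \eqref{eq:legendre}, this vector satisfies \eqref{eq:system} with $\Theta=0$.
\end{proof}

\section{Arithmetic of the recurrence}\label{sec:arithmetic}
We fix a non-zero solution $(A_k)_{k\in\K}$ for the whole section.

\begin{prop}\label{prop:size}
There is a positive integer $C$ such that
\[
N_k\coloneqq C\cdot108^{k-1/2}\,d_{2k}^3\,A_k
\]
is an integer for all $k\in\K$. Moreover, $|N_k|\le\exp\bigl((6+\log108+o(1))k\bigr)$ as $k\to\infty$.
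\end{prop}
\begin{proof}
We treat the odd primes, the prime $2$, and the real place in turn.

\noindent\textbf{(1)} Let $\RR\coloneqq\Z[1/2][[t/27]]$. By \eqref{eq:F}, the series $F_1$, $F_2$, and $1-t$ are units of $\RR$. For $j\ge0$, let $\RR_j$ be the $\RR$-module of series
\[
t^{1/2}\sum_{n\ge0}\gamma_n(t/27)^n\qquad\text{with }d_{2n+1}^j\gamma_n\in\Z[1/2]\text{ for all }n.
\]
If $\xi\in t^{1/2}\Q[[t]]$ and $D\xi\in\RR_j$, then $t\,d\xi/dt\in\RR_j$, and therefore $\xi\in\RR_{j+1}$.

We apply Lemma \ref{lem:system} to $Y=\sum_{k\in\K}A_kt^k$. Since $R_k(Y)=0$ unless $k=\pm\frac12$, there is $C\ge1$ with $C\Theta\in\RR_0$. Consider the following elements of $t^{1/2}\Q[[t]]$:
\begin{gather*}
\xi_{00}=\frac{v_{00}}{F_1F_2},\qquad\xi_{10}=\frac{F_1v_{10}-(DF_1)v_{00}}{F_2},\qquad\xi_{01}=\frac{F_2v_{01}-(DF_2)v_{00}}{F_1},\\
\xi_{11}=F_1F_2v_{11}-F_1(DF_2)v_{10}-(DF_1)F_2v_{01}+(DF_1)(DF_2)v_{00}.
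\end{gather*}
Using \eqref{eq:legendre}, the system \eqref{eq:system} becomes triangular:
\[
D\xi_{11}=F_1F_2\Theta,\qquad D\xi_{10}=\frac{\xi_{11}}{F_2^2},\qquad D\xi_{01}=\frac{\xi_{11}}{F_1^2},\qquad D\xi_{00}=\frac{\xi_{10}}{F_1^2}+\frac{\xi_{01}}{F_2^2}.
\]
Thus, we get successively that $C\xi_{11}\in\RR_1$, that $C\xi_{10},C\xi_{01}\in\RR_2$, and that $C\xi_{00}\in\RR_3$. Hence, $CY\in\RR_3$, which means that $C\cdot27^{k-1/2}d_{2k}^3A_k\in\Z[1/2]$.

\noindent\textbf{(2)} We write \eqref{eq:rec} as
\begin{equation}\label{eq:rec-solved}
A_{k+1}=\frac{(2k+1)(k^2+k+\sigma)}{(k+1)^3}A_k-\frac{P(k)}{k(k+1)^3}A_{k-1}.
\end{equation}
For $k\in\K$, we have $|k|_2=|k+1|_2=2$, $|2k+1|_2\le1/2$, $|k^2+k+\sigma|_2=16$, and $|P(k)|_2=256$. Thus,
\[
|A_{k+1}|_2\le\max\bigl(|A_k|_2,\ 16|A_{k-1}|_2\bigr),
\]
so $|A_k|_2=O(4^k)$. After multiplying $C$ by a power of $2$, every $N_k$ is an integer.

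\noindent\textbf{(3)} By \eqref{eq:rec-solved}, the matrix which takes $(A_k,A_{k-1})$ to $(A_{k+1},A_k)$ tends to a unipotent matrix. For every $\varepsilon>0$, this limit has operator norm less than $1+\varepsilon$ for a suitable norm on $\mathbb{R}^2$. Hence, $|A_k|\le e^{o(k)}$. Finally, $\log d_{2k}=(2+o(1))k$ by the prime number theorem.
\end{proof}

\begin{lem}\label{lem:divisibility}
Suppose that the solution vanishes at $p$. Then, $p$ divides $N_k$ for every $k\in\K$ with $2k/3<p\le12k$.
\end{lem}
\begin{proof}
The condition reads $p/12\le k<3p/2$. For $k<p/2$, the claim holds by definition. For $p/2\le k<3p/2$, the number $d_{2k}^3$ is divisible by $p^3$, so it suffices to show that $v_p(A_k)\ge-2$.

We use \eqref{eq:rec-solved}, starting from $A_{p/2-2},A_{p/2-1}\in p\Z_{(p)}$. The step $k=p/2-1$ gives $v_p(A_{p/2})\ge1-3=-2$. In the step $k=p/2$, the number $k+1$ is a $p$-adic unit and $A_{k-1}/k$ is $p$-integral, so $v_p(A_{p/2+1})\ge-2$. In all the remaining steps, $k(k+1)$ is a $p$-adic unit, so the bound is preserved.
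\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:count}]
Since $P$ has no zero in $\K$, two consecutive terms of a non-zero solution cannot both be zero. Thus, for large $x$, there is $k\in\K$ with $x/12-2<k\le x/12$ and $N_k\neq0$. By the prime number theorem,
\[
\sum_{2k/3<p\le12k}\log p=\Bigl(\frac{34}{3}+o(1)\Bigr)k.
\]
By Lemma \ref{lem:divisibility} and Proposition \ref{prop:size}, the primes at which the solution vanishes contribute at most $(6+\log108+o(1))k$ to this sum. The other primes therefore contribute at least
\[
\Bigl(\frac{16}{3}-\log108+o(1)\Bigr)k=(\eta+o(1))x.
\]
They are all at most $x$, so there are at least $(\eta+o(1))x/\log x$ of them.
\end{proof}

\section{Two realisations of a finite hypergeometric sum}\label{sec:sums}
Consider the two families of elliptic curves
\begin{equation}\label{eq:families}
E_1:\ y^2=\tfrac{27}{4}x^2(1-x)-t,\qquad E_2:\ y^2=x\bigl(4x(1-x)-t\bigr).
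\end{equation}
Over $\Z[1/6]$, they are smooth above $S\coloneqq\Ps^1\setminus\{0,1,\infty\}$, and their fibres at $t=0$ and $t=1$ are nodal.

Let $q$ be a power of $p$, and let $\chi$ be the quadratic character of $\F_q^\times$. All multiplicative characters take the value $0$ at $0$. For $t\in\F_q^\times$, we put
\[
a_1(t)=-\sum_{x\in\F_q}\chi\bigl(\tfrac{27}{4}x^2(1-x)-t\bigr),\qquad a_2(t)=-\sum_{x\in\F_q}\chi(x)\chi\bigl(4x(1-x)-t\bigr).
\]
For $t\neq1$, these are the traces of Frobenius on the fibres of \eqref{eq:families}. We also put $a_q(E)=q+1-\#E(\F_q)$.

We write $g(\alpha)$ for Gauss sums and $J(\alpha,\beta)=\sum_x\alpha(x)\beta(1-x)$ for Jacobi sums. We have $|J(\alpha,\beta)|\le\sqrt q$ unless $\alpha=\beta=1$. When all the characters involved are non-trivial, we have the classical relations
\begin{equation}\label{eq:gauss}
J(\alpha,\beta)=\frac{g(\alpha)g(\beta)}{g(\alpha\beta)},\qquad g(\alpha)g(\bar\alpha)=\alpha(-1)q,\qquad g(\alpha)g(\chi\alpha)=\bar\alpha(4)g(\chi)g(\alpha^2),
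\end{equation}
the last of which is due to Hasse and Davenport.

\begin{prop}\label{prop:sum}
With an absolute implied constant, we have
\[
\sum_{t\in\F_q^\times}\chi(t)a_1(t)a_2(t)=-q\,a_q(E)+O(q).
\]
\end{prop}
\begin{proof}
For a character $\rho$, let $\hat a_i(\rho)=\sum_{t\neq0}a_i(t)\rho(t)$. If $c\neq0$ or $\rho\neq\chi$, then $\sum_t\chi(c-t)\rho(t)=(\chi\rho)(c)J(\chi,\rho)$. Thus, for $\rho\neq\chi$,
\[
\hat a_1(\rho)=-(\chi\rho)(\tfrac{27}{4})J(\chi,\rho)J(\rho^2,\chi\rho),\qquad\hat a_2(\rho)=-\rho(4)J(\chi,\rho)J(\rho,\chi\rho).
\]
For $\rho=\chi$, these formulas hold up to $O(q)$. Since $|J(\chi,\chi)|=1$, we get $\hat a_i(\rho)=O(q)$ for every $\rho$.

Suppose that $\rho^{12}\neq1$. By \eqref{eq:gauss},
\[
J(\chi,\bar\rho)J(\bar\rho,\chi\bar\rho)=\frac{g(\chi)g(\bar\rho)^2}{g(\chi\bar\rho^2)}=\bar\rho(16)\frac{g(\bar\rho)^2g(\bar\rho^2)}{g(\bar\rho^4)},
\]
and the product of this number with $J(\rho^2,\rho)$ is $q\,\bar\rho(16)J(\bar\rho^3,\bar\rho)$. Hence,
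\begin{equation}\label{eq:mellin}
\hat a_1(\chi\rho)\,\hat a_2(\bar\rho)=q\,\rho(\tfrac{27}{256})\,J(\chi,\chi\rho)\,J(\bar\rho^3,\bar\rho).
\end{equation}
For the at most twelve remaining characters, both sides of \eqref{eq:mellin} are $O(q^2)$. We now average \eqref{eq:mellin} over all $\rho$. By orthogonality, we obtain
\[
\sum_{t\neq0}\chi(t)a_1(t)a_2(t)=q\sum_{x\in\F_q}\chi\bigl(z(x)(1-z(x))\bigr)+O(q),\qquad z(x)\coloneqq\tfrac{256}{27}x^3(1-x).
\]
We have $27(1-z(x))=(4x-3)^2(16x^2+8x+3)$. Thus, up to a square in $\F_q(x)$, the function $z(1-z)$ equals $x(1-x)(16x^2+8x+3)$. The substitution $x=3/(w+3)$ turns this into $9w(w^2+14w+81)/(w+3)^4$. Hence, the last sum over $x$ is $-a_q(E_0)+O(1)$, where $E_0$ is the curve $y^2=w(w^2+14w+81)$.

It remains to check that $E_0$ is isogenous to $E$. The curve $y^2=w(w^2+aw+b)$ is $2$-isogenous to $y^2=w(w^2-2aw+a^2-4b)$. This takes $E_0$ to $y^2=w(w-32)(w+4)$, which is isomorphic to $y^2=w(w-1)(w-9)$. It takes the latter curve to $y^2=w(w+4)(w+16)$, which is isomorphic to $E$.
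\end{proof}

\section{The threefold}\label{sec:threefold}
Let $\omega_i$ be the class of $dx/y$ in the relative de Rham cohomology of $E_i$.

\begin{lem}\label{lem:picard-fuchs}
Under the Gauss--Manin connection, $D^2\omega_i=c_iT\omega_i$. Moreover, $\omega_i$ and $D\omega_i$ form a basis of $H^1_{\dR}(E_i/\Q(t))$.
\end{lem}
\begin{proof}
For small $t$, we expand $dx/y$ in powers of $t$ and integrate over the circle $|x|=1/2$. Up to non-zero constants, this gives the periods
\[
\sum_{n\ge0}\frac{(1/2)_{3n}}{n!\,(2n)!}\Bigl(\frac{4t}{27}\Bigr)^n=F_1,\qquad\sum_{n\ge0}\frac{(1/2)_{2n}}{n!^2}\Bigl(\frac t4\Bigr)^n=F_2.
\]
The families are not isotrivial, so their Gauss--Manin connections are irreducible. Both claims follow.
\end{proof}

We pull back \eqref{eq:families} along $t=s^{-12}$. We put $(x,y)=(s^{-4}x_1,s^{-6}y_1)$ on $E_1$, and $(x,y)=(s^{-6}x_2,s^{-9}y_2)$ on $E_2$. This gives the families
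\[
\mathcal{E}_1:\ y_1^2=\tfrac{27}{4}x_1^2(s^4-x_1)-1,\qquad\mathcal{E}_2:\ y_2^2=4x_2^2(s^6-x_2)-x_2,
\]
which are smooth over $U\coloneqq\mathbb{A}^1\setminus\{s^{12}=1\}$, including at $s=0$. We have
\begin{equation}\label{eq:omega}
\omega_1=s^2\,dx_1/y_1,\qquad\omega_2=s^3\,dx_2/y_2.
\end{equation}

Let $X^\circ\coloneqq\mathcal{E}_1\times_U\mathcal{E}_2$. The minimal regular models of $\mathcal{E}_1$ and $\mathcal{E}_2$ over $\Ps^1$ are semistable, so their fibre product has only ordinary double points. Blowing these up, we get a smooth projective compactification $X$ of $X^\circ$ over $\Q$. All the geometric components of $X\setminus X^\circ$ are rational surfaces.

The group $\{\pm1\}^2$ acts on $X$ by inversion on the two factors. We indicate by a superscript $--$ the part of a module on which both inversions act as $-1$. The group $\mu_{12}$ acts on $X$ by $s\mapsto\zeta s$, fixing the original coordinates $x$ and $y$ of both families. We say that an element has \emph{type} $m\in\Z/12\Z$ if $\zeta$ multiplies it by $\zeta^m$. By \eqref{eq:omega} and Serre duality, the types on the fibres at $s=0$ are as follows:
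\begin{equation}\label{eq:types}
\begin{array}{c|cc}
 & H^0(\Omega^1) & H^1(\OO)\\ \hline
\mathcal{E}_1 & -2 & 2\\
\mathcal{E}_2 & -3 & 3
\end{array}
\end{equation}

\begin{defi}
We denote by $V$ the part of type $6$ of $H^3(X)^{--}$. The corresponding projector is defined over $\Q$, so $V$ has $\ell$-adic realisations $V_\ell$ and a de Rham realisation $V_{\dR}$ over $\Q$.
\end{defi}

Let $\MM$ be the local system on $S$ obtained by twisting $H^1(E_1)\otimes H^1(E_2)$ by the quadratic character of the cover $\sqrt t$. Let $j\colon S\to\Ps^1$ be the inclusion. The local monodromy of $\MM$ at $t=0$ is minus a unipotent matrix. By \eqref{eq:types}, its eigenvalues at $t=\infty$ are $\zeta^{6\pm2\pm3}$, with $\zeta$ a primitive twelfth root of unity. In particular, $\MM$ has no local invariants at either point.

\begin{lem}\label{lem:parabolic}
Restriction to $X^\circ$ identifies $V$ with the subspace $H^1(\Ps^1,j_*\MM)$ of $H^1(S,\MM)$.
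\end{lem}
\begin{proof}
The kernel of $H^3(X)\to H^3(X^\circ)$ is spanned by the Gysin images of the first cohomology groups of desingularisations of the boundary components \cite[8.2.8]{Deligne}. These components are rational, so the kernel is zero. The image is the part of weight $3$.

By the Leray spectral sequence, $H^3(X^\circ)^{--}=H^1(U,H^1(\mathcal{E}_1)\otimes H^1(\mathcal{E}_2))$. By \eqref{eq:types}, removing $s=0$ does not affect the part of type $6$, which is therefore $H^1(S,\MM)$. The part of weight $3$ of this group is $H^1(\Ps^1,j_*\MM)$.
\end{proof}

\begin{prop}\label{prop:galois}
For every prime $\ell$, the Galois representations $V_\ell$ and $H^1_{\et}(E_{\overline{\Q}},\Q_\ell)(-1)$ are isomorphic. Consequently, $\dim V_{\dR}=2$, $\dim F^2V_{\dR}=1$, and $F^3V_{\dR}=0$.
\end{prop}
\begin{proof}
Let $p$ be large, and let $q$ run over the powers of $p$. The sheaf $j_*\MM$ has cohomology only in degree $1$, and its stalks have weights at most $2$. Moreover, $|a_i(1)|=1$. By Lemma \ref{lem:parabolic}, the trace formula, and Proposition \ref{prop:sum}, we get
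\[
\operatorname{Tr}(\operatorname{Fr}_q\mid V_\ell)=-\sum_{t\in\F_q^\times}\chi(t)a_1(t)a_2(t)+O(q)=q\,a_q(E)+O(q).
\]
On both representations, the eigenvalues of $\operatorname{Fr}_p$ have absolute value $p^{3/2}$. Their $m$-th power sums agree up to $O(p^m)$, so the two multisets of eigenvalues are equal. By the Chebotarev density theorem, the two representations have the same semisimplification. The second one is irreducible \cite[Chapter IV]{Serre68}, so they are isomorphic. The last statement follows by comparing Hodge--Tate weights.
\end{proof}

For $k\in\K$, consider the $3$-form
\[
\beta_k\coloneqq s^{12k}\,\omega_1\wedge\omega_2\wedge\frac{ds}{s}=s^{12k+4}\,\frac{dx_1}{y_1}\wedge\frac{dx_2}{y_2}\wedge ds.
\]
It is regular on $X^\circ$, it is odd under both inversions, and it has type $6$.

\begin{lem}\label{lem:beta}
The class of $\beta_k$ is the restriction of an element of $V_{\dR}$.
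\end{lem}
\begin{proof}
We may work over $\C$. By Lemma \ref{lem:parabolic}, we must show that the class vanishes on small punctured discs around $t=0,1,\infty$. Around $0$ and $\infty$, the cohomology of $\MM$ is zero. Around $1$, it is detected by pairing with the invariant flat sections of $\MM^\vee$ and taking residues. The pairing of $\beta_k$ with such a section is $f(t)\,dt$, where $f$ is single-valued. Periods of $\omega_1$ and $\omega_2$ grow at most logarithmically at $t=1$, so $f(t)=O(\log^2|1-t|)$. Thus, $f$ is holomorphic at $1$, and the residue is zero.
\end{proof}

\section{The divided Frobenius}\label{sec:frobenius}
We spread $X$, $X^\circ$, and the group action out over $R=\Z[1/N]$, with $6\mid N$. We take $N$ so divisible that $X$ is smooth and projective over $R$, and that its Hodge and de Rham cohomology groups are free. Then, $V_{\dR}$ has a natural lattice $V_R$, in which $F^2V_R$ is a direct summand of rank $1$. By Lemma \ref{lem:beta}, we may also assume that the classes of $\beta_{1/2}$ and $\beta_{3/2}$ in $H^3_{\dR}(X^\circ/R)$ are restrictions of elements $b_{1/2},b_{3/2}\in V_R$.

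For the rest of the paper, $p$ is a sufficiently large prime, and a bar denotes reduction modulo $p$. In particular, $\overline V=V_R/pV_R$ is a direct summand of $H^3_{\dR}(\overline X)$. The crystalline Frobenius is divisible by $p^2$ on $F^2H^3_{\dR}(X/\Z_p)$. Dividing by $p^2$ and reducing gives the \emph{divided Frobenius}
\[
\varphi_2\colon F^2H^3_{\dR}(\overline X)\longrightarrow H^3_{\dR}(\overline X).
\]
We rely on two known descriptions of it.
\begin{enumerate}
\item[(A)] The space $H^3_{\dR}(\overline X)$, with its Hodge filtration and divided Frobenius maps, is the Fontaine--Laffaille module of the $\operatorname{Gal}(\overline{\Q}_p/\Q_p)$-module $H^3_{\et}(X_{\overline{\Q}_p},\F_p)$. This is compatible with automorphisms and with unramified base change \cite{FM}. The Fontaine--Laffaille functor is fully faithful on modules with filtration in $[0,p-2]$ \cite{FL}.
\item[(B)] There is a morphism $\Omega^2_{\overline X}[-2]\to\operatorname{Fr}_*\Omega^\bullet_{\overline X}$ in the derived category of $\OO_{\overline X}$-modules \cite[Th\'eor\`eme 2.1]{DI}. The map $\varphi_2$ is the composite of $F^2H^3_{\dR}(\overline X)\to H^1(\overline X,\Omega^2)$ with the map that this morphism induces on cohomology \cite{HW}.
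\end{enumerate}

\begin{prop}\label{prop:split}
If $p$ is a split prime of $E$, then $\varphi_2(F^2\overline V)=F^2\overline V$.
\end{prop}
\begin{proof}
Let $W$ be the part of type $6$ of $H^3_{\et}(X_{\overline{\Q}},\F_p)^{--}$. Since $p$ is large, $W$ is the reduction of a lattice in $V_p$, and $E[p]$ is irreducible \cite{Serre72}. By Proposition \ref{prop:galois} and the Brauer--Nesbitt theorem, $W\cong E[p]^\vee(-1)$.

If \eqref{eq:extension} splits, then the inertia invariants of $E[p]$ form a complement to $\mu_p$ which is stable under the decomposition group. Thus, $W$ is a direct sum of two characters of $\operatorname{Gal}(\overline{\Q}_p/\Q_p)$. By (A), $\overline V$ is a direct sum of two Fontaine--Laffaille modules of rank $1$. The line $F^2\overline V$ is one of them, and its filtration jumps in degree $2$. Hence, $\varphi_2$ maps it onto itself.
\end{proof}

\subsection{A linear form attached to the fibre at $s=0$}
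Let $\nu$ be the element of $\{5,11,13,19\}$ such that $p\equiv\nu+6\pmod{12}$. We choose solutions $u_1$ and $u_2$ from \eqref{eq:u}, viewed as power series in $s$, such that
\[
u\coloneqq u_1u_2\in s^\nu\bigl(1+s^{12}\Q[[s^{12}]]\bigr).
\]
In \eqref{eq:u}, we have $2b\in\{\frac13,\frac53,\frac12,\frac32\}$, so $(2b)_m\,m!$ is a $p$-adic unit for $m\le p/4$. Thus, $u_1$ and $u_2$ are $p$-integral modulo $s^{3p}$.

Let $M_i\coloneqq H^1_{\dR}(\mathcal{E}_i/U_R)$ and $M\coloneqq M_1\otimes M_2$. Since $U$ is an affine curve, the Leray spectral sequence gives
\[
H^3_{\dR}(\overline{X}{}^\circ)^{--}=\overline M\,ds/\nabla\overline M.
\]
Multiplication by $s^p$ commutes with the differential, and acts compatibly on both sides.

\begin{lem}\label{lem:lambda}
There is a linear form $\lambda_p\colon H^3_{\dR}(\overline{X}{}^\circ)\to\F_p$ with the following properties:
\begin{enumerate}
\item $\lambda_p$ is zero on $s^pH^3_{\dR}(\overline{X}{}^\circ)$;
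\item for $k\in\K$, the value $\lambda_p(\beta_k)$ is the reduction of the coefficient of $s^{p-12k}$ in $u$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:picard-fuchs}, there is a unique horizontal $\OO(U_R)$-linear map $h_i\colon M_i\to\Q((s))$ with $h_i(\omega_i)=u_i$. The connection has no singularity at $s=0$, so $h_i$ takes values in $\Q[[s]]$.

We express generators of $M_i$ in the basis $\omega_i,D\omega_i$. The coefficients are finitely many rational functions which do not depend on $p$. For large $p$, their expansions lie in $s^{-c}\Z_{(p)}[[s]]$, with $c$ independent of $p$. Moreover, $D=-\frac1{12}(1-s^{-12})s\frac{d}{ds}$. It follows that all the values of $h_i$ are $p$-integral modulo $s^{2p}$. Hence, $h_1\otimes h_2$ reduces to a horizontal map
\[
h\colon\overline M\longrightarrow\F_p[s]/(s^{2p}).
\]

For $m\in\overline M$, we define $\lambda_p(m\,ds)$ to be the coefficient of $s^{p-1}$ in $h(m)$. In characteristic $p$, this coefficient is zero in every derivative. Thus, $\lambda_p$ is zero on $\nabla\overline M$. We extend $\lambda_p$ to $H^3_{\dR}(\overline{X}{}^\circ)$ by projecting onto the part $H^3_{\dR}(\overline{X}{}^\circ)^{--}$. Property (1) holds since $h$ is linear, and property (2) holds since $h(s^{12k-1}\omega_1\otimes\omega_2)=s^{12k-1}u$.
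\end{proof}

We also write $\lambda_p$ for the linear form on $\overline V$ obtained by restriction to $\overline{X}{}^\circ$.

\begin{prop}\label{prop:kernel}
The form $\lambda_p$ is zero on $\varphi_2(F^2\overline V)$.
\end{prop}
\begin{proof}
Let $\omega\in F^2\overline V$, and let $\omega^\circ$ be its image in $H^1(\overline{X}{}^\circ,\Omega^2)^{--}$. We claim that $\omega^\circ$ is divisible by $s$.

We write $\Omega^i_{\mathrm{rel}}$ for the differentials of $\overline{X}{}^\circ$ over $\overline U$, and consider the exact sequence
\[
0\longrightarrow ds\wedge\Omega^1_{\mathrm{rel}}\longrightarrow\Omega^2\longrightarrow\Omega^2_{\mathrm{rel}}\longrightarrow0.
\]
The product of the two inversions acts on $H^1(\overline{X}{}^\circ,\Omega^2_{\mathrm{rel}})$ as $(-1)^3$, so $H^1(\overline{X}{}^\circ,\Omega^2_{\mathrm{rel}})^{--}=0$. Since $p\nmid6$, the class $\omega^\circ$ is therefore the image of an element of type $6$ of the $\OO(\overline U)$-module
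\[
L\coloneqq ds\otimes H^1(\overline{X}{}^\circ,\Omega^1_{\mathrm{rel}})^{--}.
\]
By the K\"unneth formula and \eqref{eq:types}, the fibre $L/sL$ is the sum of two lines, of types $1-2+3=2$ and $1+2-3=0$. Thus, every element of type $6$ of $L$ lies in $sL$. This proves the claim.

Now, we restrict the morphism in (B) to $\overline{X}{}^\circ$. It induces a map
\[
H^1(\overline{X}{}^\circ,\Omega^2)\longrightarrow H^3(\overline{X}{}^\circ,\operatorname{Fr}_*\Omega^\bullet)=H^3_{\dR}(\overline{X}{}^\circ),
\]
which sends $\omega^\circ$ to the restriction of $\varphi_2(\omega)$. This map is $\OO(\overline U)$-linear, where $s$ acts on the target as multiplication by $s^p$. By the claim, the restriction of $\varphi_2(\omega)$ lies in $s^pH^3_{\dR}(\overline{X}{}^\circ)$. We conclude by Lemma \ref{lem:lambda}(1).
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{theo:congruence}]
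If $E$ has only finitely many split primes, then any non-zero solution will do. We therefore assume that it has infinitely many.

Let $\Lambda\colon V_R\to R$ be a surjective linear form with kernel $F^2V_R$. Let $(A_k)$ be the solution with
\[
A_{1/2}=\Lambda(b_{1/2}),\qquad A_{3/2}=\Lambda(b_{3/2}).
\]
This solution does not depend on any prime. Now, let $p$ be a large split prime. By Propositions \ref{prop:split} and \ref{prop:kernel}, the form $\lambda_p$ is zero on $F^2\overline V$. Thus, $\lambda_p=\gamma\overline\Lambda$ on $\overline V$, for some $\gamma\in\F_p$.

By Lemma \ref{lem:lambda}(2), $\lambda_p(\beta_k)$ is the reduction of the coefficient of $t^{k-p/12}$ in $u$. Since $k-p/12\equiv k\pmod p$, Corollary \ref{cor:product} shows that the sequence $(\lambda_p(\beta_k))_{k\in\K}$ satisfies \eqref{eq:rec} in $\F_p$. The coefficient $k(k+1)^3$ is a $p$-adic unit as long as $k+1<p/2$. By induction, for every $k<p/2$, the number $A_k$ is $p$-integral and
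\[
\lambda_p(\beta_k)=\gamma\,\overline{A_k}.
\]
Let $k_0=(p-\nu)/12$, which lies in $\K$ by the choice of $\nu$. Since $u$ begins with $s^\nu$, we have $\lambda_p(\beta_{k_0})=1$, and $\lambda_p(\beta_k)=0$ for $k>k_0$. The first equality shows that $\gamma\neq0$ and that the solution is non-zero. The second one then gives $\overline{A_k}=0$ for $k_0<k<p/2$. As $k_0<p/12$, the solution vanishes at $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Theorems \ref{theo:congruence} and \ref{theo:count}, the primes which are not split primes of $E$ have lower density at least $\eta$. Since $E$ has no complex multiplication, its supersingular primes have density zero \cite{Serre81}. Every other prime of good reduction which is not split is wild.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Since $\operatorname{End}(E_{\overline{\Q}})=\Z$, the curve $E'$ is isogenous over $\Q$ to a quadratic twist of $E$. Thus, for all large $p$, the groups $E'[p]$ and $E[p]$ are isomorphic as inertia modules, and the two curves have the same large wild primes. At a wild prime, the inertia group acts through a group of order $p(p-1)$. Moreover, $q_{E'}$ is not a $p$-th power, so $q_{E'}\not\equiv1\pmod{p^2}$.
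\end{proof}

\end{document}
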